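\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.25in]{geometry}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Counting polynomial progressions]{Quasipolynomial counting in the polynomial Szemer\'edi theorem}
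\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_1,\dots,P_m\in\Z[y]$ be arbitrary polynomials with zero constant term. We prove that a subset of $\F_p$ of density $\alpha$ contains at least $\exp(-(\log(3/\alpha))^{C})p^2$ progressions $x,x+P_1(y),\dots,x+P_m(y)$ once $p$ is large in terms of $\alpha$ and the polynomials. The same bound holds for polynomial multiple recurrence in every measure-preserving system, along a syndetic set of times. The quasipolynomial shape is best possible in general. The proof reduces the polynomial Szemer\'edi theorem to a bounded number of applications of Szemer\'edi's theorem, and then inserts the recent quasipolynomial bound for arithmetic progressions.
\end{abstract}

\maketitle

\section{Introduction}

For $P_1,\dots,P_m\in\Z[y]$, a prime $p$, and $0<\alpha\leq 1$, let $c_{P_1,\dots,P_m}(\alpha;\F_p)$ be the minimum of
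\[
\frac{\#\{(x,y)\in\F_p^2:x,x+P_1(y),\dots,x+P_m(y)\in A\}}{p^2}
\]
over all $A\subset\F_p$ with $|A|\geq\alpha p$. By Szemer\'edi's theorem~\cite{Sz} and the averaging argument of Varnavides~\cite{V}, the quantity $c_{y,2y,\dots,(k-1)y}(\alpha;\F_p)$ is bounded below by a positive function of $\alpha$ and $k$. Following work of Gowers~\cite{G}, Kelley and Meka~\cite{KM}, and Leng, Sah, and Sawhney~\cite{LSS}, among others, a recent preprint of OpenAI~\cite{O} gives
\begin{equation}\label{linear}
c_{y,2y,\dots,(k-1)y}(\alpha;\F_p)\geq\exp\big(-(\log(3/\alpha))^{C_k}\big).
\end{equation}
Behrend's construction~\cite{B} shows that, for $k\geq 3$, small $\alpha$, and large $p$, the left side is at most $\exp(-c(\log(1/\alpha))^2)$. So only the value of $C_k$ is in question.

Bergelson and Leibman~\cite{BL} extended Szemer\'edi's theorem to all polynomials with $P_1(0)=\dots=P_m(0)=0$. The uniform version of their theorem~\cite{BHMP} bounds $c_{P_1,\dots,P_m}(\alpha;\F_p)$ from below independently of $p$, but gives no information about the dependence on $\alpha$.

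That dependence is understood for some special families. After the three-term results of Bourgain and Chang~\cite{BC}, Peluse~\cite{P1}, and Dong, Li, and Sawin~\cite{DLS}, Peluse~\cite{P2} proved that
\[
c_{P_1,\dots,P_m}(\alpha;\F_p)=\alpha^{m+1}+O_{P_1,\dots,P_m}(p^{-\gamma})
\]
for linearly independent polynomials with zero constant term. Kuca~\cite{K1}~\cite{K2}, Leng~\cite{Leng}, and Altman and Sawhney~\cite{AS} went on to treat classes of linearly dependent polynomials, by showing that the polynomial count is asymptotic to the count of a system of linear forms. For these classes one can then appeal to~\eqref{linear}.

This comparison is false in general. The standard example is $x,x+y,x+2y,x+y^2$, whose terms satisfy
\begin{equation}\label{identity}
(x^2+2x)-2(x+y)^2+(x+2y)^2-2(x+y^2)=0.
\end{equation}
The identity ties quadratic structure at the first three points to linear structure at the fourth. No system of linear forms behaves in this way, because the polynomial relations among linear forms split into homogeneous ones. The effect of such identities is studied in~\cite{F},~\cite{L4},~\cite{K2}, and~\cite{K3}, and is described as an obstacle to quantitative results in~\cite{BGS}. We know of no published explicit lower bound for $c_{P_1,\dots,P_m}(\alpha;\F_p)$, independent of $p$, that covers general polynomials.

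In this paper, we show that~\eqref{linear} holds in large prime fields for every polynomial progression. Call $P_1,\dots,P_m\in\Z[y]$ \textit{jointly intersective} if they have a common root modulo every positive integer. This is the case when $P_1(0)=\dots=P_m(0)=0$. Bergelson, Leibman, and Lesigne~\cite{BLL} showed that the jointly intersective families are exactly those for which the polynomial Szemer\'edi theorem holds in the integers.

\begin{theorem}\label{field}
Let $P_1,\dots,P_m\in\Z[y]$ be jointly intersective. There exists $C>0$, depending only on $P_1,\dots,P_m$, such that
\[
c_{P_1,\dots,P_m}(\alpha;\F_p)\geq\exp\big(-(\log(3/\alpha))^{C}\big)
\]
for every $0<\alpha\leq 1$ and every prime $p\geq p_0(\alpha,P_1,\dots,P_m)$.
\end{theorem}

The same method gives a Khintchine-type theorem. Recall that a set of integers is \textit{syndetic} if it has bounded gaps.

\begin{theorem}\label{ergodic}
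Let $P_1,\dots,P_m\in\Z[y]$ be jointly intersective. There exists $C>0$, depending only on $P_1,\dots,P_m$, such that the following holds. If $T$ is an invertible measure-preserving transformation of a probability space $(X,\mu)$ and $\mu(A)\geq\alpha>0$, then
\[
\mu(A\cap T^{-P_1(n)}A\cap\dots\cap T^{-P_m(n)}A)\geq\exp\big(-(\log(3/\alpha))^{C}\big)
\]
for a syndetic set of $n\in\Z$.
\end{theorem}

By Furstenberg's correspondence principle, Theorem~\ref{ergodic} also holds for subsets of $\Z$, with upper Banach density in place of $\mu$. Lower bounds of the form $\alpha^{m+1}-\ve$ are known for linearly independent polynomials~\cite{FK} and, in ergodic systems, for certain families with $m\leq 3$~\cite{BHK}~\cite{F}; see also~\cite{DLMS}. The examples of Bergelson, Host, Kra, and Ruzsa~\cite{BHK} show that no fixed power of $\alpha$ works in general, even for ergodic systems.

Both theorems come from a reduction that can be combined with any bound in Szemer\'edi's theorem. Let $N_k(\alpha)$ be the least $N$ such that every subset of $[N]:=\{1,\dots,N\}$ with at least $\alpha N$ elements contains a nontrivial $k$-term arithmetic progression. Set
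\[
\sigma_k(\alpha):=\frac{\alpha}{2N_k(\alpha/2)^2},
\]
and let $\sigma_k^{(R)}$ be the $R$-fold iterate of $\sigma_k$.

\begin{theorem}\label{reduction}
Let $P_1,\dots,P_m\in\Z[y]$ be jointly intersective. There exist $k,R\in\N$, depending only on $P_1,\dots,P_m$, such that Theorems~\ref{field} and~\ref{ergodic} hold with $\sigma_k^{(R)}(\alpha)$ in place of $\exp(-(\log(3/\alpha))^{C})$.
\end{theorem}

Theorem~1.1 of~\cite{O} states that, for a suitable $A_k$, every subset of $[N]$ of density at least $\alpha$ contains a nontrivial $k$-term progression as soon as $\log N\geq A_k(2+\log(1/\alpha))^{A_k}$. It follows that $\log(3/\sigma_k(\alpha))\leq(\log(3/\alpha))^{A}$ for some $A=A(k)$, so Theorem~\ref{reduction} yields Theorems~\ref{field} and~\ref{ergodic} with $C=A^R$. This is the only place where we use~\cite{O}. Gowers's bound~\cite{G} in its place gives the reciprocal of a tower of exponentials in $1/\alpha$ whose height depends only on the polynomials.

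We note two limitations. We treat only prime fields. Also, the threshold $p_0$ comes from a compactness argument, so Theorem~\ref{field} does not bound the size of the largest progression-free subset of $\F_p$. One expects that size to be $O(p\exp(-(\log p)^c))$ for every family with zero constant terms, and we do not prove this.

We now describe the proof of Theorem~\ref{reduction}. Known structure theorems let us replace the set $A$ by a nilsequence on a nilmanifold $G/\Gamma$. The degree of this nilsequence is bounded in terms of the polynomials, but the dimension of $G$ is not. The count of progressions becomes an integral over a subnilmanifold of $(G/\Gamma)^{m+1}$ that contains a diagonal. Such an integral is positive because of the contribution from a neighborhood of the diagonal, but this contribution decays with the dimension. What we need is a lower bound that does not depend on the dimension.

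We obtain one by growing the subnilmanifold out of the diagonal. Suppose that a product set $B^{m+1}$ has large measure in the subnilmanifold with Lie algebra $\fn$. Let $X=(X_0,\dots,X_m)\in\fn$ and $J=(J_0,\dots,J_m)\in\Z^{m+1}$. Szemer\'edi's theorem, applied to the flow generated by $X$, gives many points whose orbits lie in $B^{m+1}$ at all of the times $J_0t,\dots,J_mt$. Reading off the $i$th coordinate at time $J_it$ produces a new point of $B^{m+1}$, displaced in the direction $(J_0X_0,\dots,J_mX_m)$. This direction need not belong to $\fn$, and a whole subspace of such directions can be gained at the price of one application of $\sigma_k$. The chain rule
\[
\partial_y\, v(x+P_i(y))=P_i'(y)\,v'(x+P_i(y))
\]
then shows that the multipliers $J=(0,P_1'(r),\dots,P_m'(r))$, for a few small integers $r$, produce the entire subnilmanifold in a bounded number of steps. The intermediate subnilmanifolds need not come from any linear or polynomial configuration, which is why identities such as~\eqref{identity} cause no difficulty.

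The paper is organized as follows. Section~\ref{prelims} fixes notation, states the results that we quote, and reduces Theorem~\ref{reduction} to a statement about nilsequences, Theorem~\ref{main}. Section~\ref{distribution} identifies the subnilmanifolds on which polynomial progressions equidistribute. Section~\ref{pf} works through an example and then derives Theorem~\ref{main} from Lemma~\ref{ind}, which is proved in Section~\ref{lemmas}.

\section{Preliminaries}\label{prelims}

\subsection{Definitions and notation}
Fix jointly intersective $P_1,\dots,P_m\in\Z[y]$ of degree at most $d$, and set $P_0:=0$. Discarding repetitions, we may assume that $P_0,\dots,P_m$ are distinct and that $m\geq 1$. The $P_i$ have a common root $y_0\in\C$. Indeed, otherwise some $\Z[y]$-linear combination of them would be a nonzero integer, and they would have no common root modulo any integer of larger absolute value. In particular, $P_i-P_j$ is nonconstant for $i\neq j$. For a function $v$ of one variable, we write
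\[
v^P(x,y):=\big(v(x+P_0(y)),\dots,v(x+P_m(y))\big).
\]

A \textit{nilmanifold} is a quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice in $G$. We write $\fg$ for the Lie algebra of $G$ and $\fg_\Q$ for the $\Q$-span of $\log\Gamma$. A subspace of $\fg$ is \textit{rational} if it is spanned by elements of $\fg_\Q$. We use the following facts from Chapter~5 of~\cite{CG}.
\begin{itemize}
\item The set $\fg_\Q$ is a Lie algebra over $\Q$ with $\fg_\Q\otimes\R=\fg$. It has a basis whose $\Z$-span $L$ satisfies $\exp(L)\subset\Gamma$.
\item If $c\in\exp(\fg_\Q)$, then $c\Gamma c^{-1}$ is a lattice that gives rise to the same $\fg_\Q$.
\item If $\fh$ is a rational subalgebra and $H=\exp(\fh)$, then $H\cap\Gamma$ is a lattice in $H$. Thus $H\Gamma/\Gamma$ is compact and carries a unique $H$-invariant probability measure, which we denote by $\mu_\fh$.
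\end{itemize}
These notions will mostly be applied to $G^{m+1}/\Gamma^{m+1}$. For $J\in\Z^{m+1}$ and $X\in\fg^{m+1}$, set $JX:=(J_0X_0,\dots,J_mX_m)$. The bracket is computed coordinatewise, so
\begin{equation}\label{bracket}
[JX,Y]=[X,JY]=J[X,Y].
\end{equation}
We write $\fh=C^1\fh\supset C^2\fh\supset\cdots$ for the lower central series of a Lie algebra $\fh$.

A nilmanifold is \textit{filtered of degree $s$} if it comes with rational subspaces
\[
\fg=\fg_0=\fg_1\supset\fg_2\supset\dots\supset\fg_{s+1}=\fg_{s+2}=\dots=\{0\}
\]
such that $[\fg_i,\fg_j]\subset\fg_{i+j}$. In this case $C^{s+1}\fg=\{0\}$. A \textit{polynomial sequence} in one or two variables is a map $g$ into $G$ such that $\log g$ is a polynomial whose coefficients of total degree $j$ lie in $\fg_j$. We allow the variables to be real. By the Baker--Campbell--Hausdorff formula, polynomial sequences form a group under pointwise multiplication, and on the integers they agree with the polynomial sequences of~\cite{GT}.

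If $g$ is a polynomial sequence in two variables and $F:G/\Gamma\to\C$ is continuous, then by a theorem of Leibman~\cite{L2} the averages of $F(g(x,y)\Gamma)$ converge along every F{\o}lner sequence in $\Z^2$, always to the same limit. We denote the limit by $\E_{x,y\in\Z}F(g(x,y)\Gamma)$, and use $\E_{x\in\Z}$ in the same way.

Finally, fix a nonprincipal ultrafilter $\U$ on $\N$. A property holds for \textit{almost all $\nu$} if it holds on a set belonging to $\U$, and $\lim_\U$ denotes the limit in $\nu$ along $\U$.

\subsection{Counting progressions}
We always take $k\geq 3$, and we set $\sigma_k(0):=0$. The function $\sigma_k$ is nondecreasing. A one-element set contains no nontrivial progression, so $N_k(\alpha/2)>2/\alpha$ and $\sigma_k(\alpha)\leq\alpha^3/8$. In particular,
\begin{equation}\label{absorb}
\sigma_k(b)\leq\frac{\alpha}{8}\,b\qquad\text{whenever }0\leq b\leq\alpha\leq 1,
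\end{equation}
so a loss of a factor $\alpha/8$ can be absorbed by one more iteration of $\sigma_k$.

Szemer\'edi's theorem enters only through the following form of Varnavides's argument.

\begin{lemma}\label{varnavides}
Let $T$ be an invertible measure-preserving transformation of a probability space $(X,\mu)$, let $\mu(E)\geq\alpha>0$, and set $N:=N_k(\alpha/2)$. Then
\[
\frac1N\sum_{t=1}^N\mu\big(E\cap T^{-t}E\cap\dots\cap T^{-(k-1)t}E\big)\geq\sigma_k(\alpha).
\]
\end{lemma}
\begin{proof}
The set $\{n\in[N]:T^nx\in E\}$ has average size at least $\alpha N$. It therefore has size at least $\alpha N/2$ for a set of $x$ of measure at least $\alpha/2$. For each such $x$, it contains $a,a+t,\dots,a+(k-1)t$ for some $a,t\in[N]$. The measure of the set of $x$ for which a given pair $(a,t)$ works is the $t$th summand above, whatever the value of $a$. Thus $N$ times the sum is at least $\alpha/2$.
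\end{proof}

Theorem~\ref{reduction} will follow from the next result. Its essential feature is that $k$ and $R$ do not depend on the nilmanifold.

\begin{theorem}\label{main}
For every $s\geq 1$ there exist $k,R\in\N$, depending only on $s$ and $P_1,\dots,P_m$, such that the following holds. Let $G/\Gamma$ be a filtered nilmanifold of degree $s$, let $F:G/\Gamma\to[0,1]$ be continuous, and let $(g_\nu)_{\nu\in\N}$ be polynomial sequences in one variable with
\[
\lim_\U\E_{x\in\Z}F(g_\nu(x)\Gamma)\geq\alpha>0.
\]
Then there exists $W_0\in\N$ such that
\[
\lim_\U\E_{x,y\in\Z}\prod_{i=0}^mF\big(g_\nu(x+P_i(Wy+r))\Gamma\big)\geq\sigma_k^{(R)}(\alpha)
\]
whenever $W\in\N$ and $r\in\Z$ are such that $W_0$ divides $W,P_1(r),\dots,P_m(r)$.
\end{theorem}

\subsection{Decomposing functions}
For $f_0,\dots,f_m:\F_p\to\C$, define
\[
\Lambda(f_0,\dots,f_m):=\E_{x,y\in\F_p}\prod_{i=0}^mf_i(x+P_i(y)),
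\]
and abbreviate $\Lambda(f,\dots,f)$ to $\Lambda(f)$. We quote three results in order to pass from sets to nilsequences. The first is control by a Gowers norm, which applies because the differences $P_i-P_j$ are nonconstant.

\begin{proposition}[Proposition~2.2 of~\cite{P2}]\label{pet}
There exist $s\geq 1$ and $\beta>0$, depending only on $P_1,\dots,P_m$, such that
\[
|\Lambda(f_0,\dots,f_m)|\leq\min_i\|f_i\|_{U^{s+1}}^\beta+O_{P_1,\dots,P_m}(p^{-\beta})
\]
for all large primes $p$ and all $f_0,\dots,f_m:\F_p\to\C$ bounded in modulus by $1$.
\end{proposition}

The second is a weak form of the periodic regularity lemma of Candela and Sisask. It rests on a periodic version of the inverse theorem of Green, Tao, and Ziegler~\cite{GTZ}, due to Szegedy and to Manners~\cite{M}.

\begin{proposition}[From Theorem~3.4 of~\cite{CS}]\label{regularity}
Let $s\geq 1$ and $\ve>0$. There exist $M>0$ and a finite list of filtered nilmanifolds of degree $s$, each with a metric, such that the following holds. For every prime $p$, every $f:\F_p\to[0,1]$ can be written as
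\[
f=f_a+f_b+f_c,
\]
where $f_a$ takes values in $[0,1]$, both $f_b$ and $f_c$ take values in $[-1,1]$, $\E_x|f_b(x)|\leq\ve$, $\|f_c\|_{U^{s+1}}\leq\ve$, and $f_a(n)=F(g(n)\Gamma)$. Here $G/\Gamma$ is on the list, $F$ has Lipschitz norm at most $M$, and $g$ is a polynomial sequence with $g(n+p)\Gamma=g(n)\Gamma$ for all $n\in\Z$.
\end{proposition}

Replacing $F$ by $\max(0,\min(1,\operatorname{Re}F))$, we may assume that $F$ takes values in $[0,1]$.

The third result is due to Host and Kra~\cite{HK1}~\cite{HK2} and Leibman~\cite{L3}.

\begin{proposition}\label{characteristic}
There exists $s\geq 1$, depending only on $m$ and $d$, with the following property. Let $Q_0=0,Q_1,\dots,Q_m\in\Z[y]$ have degree at most $d$ and nonconstant pairwise differences. For every invertible system $(X,\mu,T)$ and $f\in L^\infty(\mu)$, the limit
\[
\lim_{N-M\to\infty}\E_{M<n\leq N}\int\prod_{i=0}^mf(T^{Q_i(n)}x)\,d\mu(x)
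\]
exists. If the system is ergodic, the limit is unchanged when $f$ is replaced by its conditional expectation on the Host--Kra factor $\mathcal{Z}_s$, which is an inverse limit of ergodic $s$-step nilsystems.
\end{proposition}

An ergodic nilsystem is uniquely ergodic. Moreover, if $f$ is a continuous $[0,1]$-valued function on an $s$-step nilsystem and $x_0$ is any point, then $f(T^nx_0)=F(g(n)\Gamma)$ for a polynomial sequence $g$ on a filtered nilmanifold of degree $s$ and a continuous $F:G/\Gamma\to[0,1]$. This is the usual lifting to a connected, simply connected group; see~\cite{L1} or~\cite{HK3}.

\begin{proof}[Proof of Theorem~\ref{reduction} assuming Theorem~\ref{main}]
Let $s$ be large enough for both Proposition~\ref{pet} and Proposition~\ref{characteristic}. Let $k$ and $R$ be given by Theorem~\ref{main}, and write $\sigma:=\sigma_k$. We prove both conclusions with the lower bound $\sigma^{(R+2)}(\alpha)$.

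\textit{Prime fields.} Suppose that there are primes $p_\nu\to\infty$ and sets $A_\nu\subset\F_{p_\nu}$ of density at least $\alpha$ with $\Lambda(1_{A_\nu})<\sigma^{(R+2)}(\alpha)$. Choose $0<\ve\leq\alpha/4$ with
\[
(m+1)(\ve+\ve^\beta)\leq\tfrac12\sigma^{(R)}(\alpha/2),
\]
and apply Proposition~\ref{regularity} to each $1_{A_\nu}$. After passing to a subsequence, the nilmanifold $G/\Gamma$ is the same for all $\nu$, and by the Arzel\`a--Ascoli theorem the Lipschitz functions converge uniformly to some $F:G/\Gamma\to[0,1]$. Let $g_\nu$ be the polynomial sequences, and regard $f_\nu(n):=F(g_\nu(n)\Gamma)$ as a function on $\F_{p_\nu}$.

The mean of $f_\nu$ is at least $\alpha-2\ve-o(1)\geq\alpha/2-o(1)$. Replacing the arguments of $\Lambda$ one at a time and using Proposition~\ref{pet} gives
\[
|\Lambda(1_{A_\nu})-\Lambda(f_\nu)|\leq(m+1)(\ve+\ve^\beta)+o(1).
\]
Take $W_0$ from Theorem~\ref{main}, and choose $r$ with $W_0\mid P_i(r)$ for all $i$. Once $p_\nu>W_0$, the map $y\mapsto W_0y+r$ permutes $\F_{p_\nu}$, so the average in Theorem~\ref{main} with $W=W_0$ equals $\Lambda(f_\nu)$. Hence
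\[
\lim_\U\Lambda(1_{A_\nu})\geq\tfrac12\sigma^{(R)}(\alpha/2)\geq\tfrac12\sigma^{(R+1)}(\alpha)>\sigma^{(R+2)}(\alpha)
\]
by~\eqref{absorb}, which is a contradiction.

\textit{Measure-preserving systems.} Passing to the factor generated by $A$, we may assume that $X$ is a standard probability space. For each $j\in\N$, choose $r_j$ such that $j!$ divides every $P_i(r_j)$. Let $L_j(\mu,f)$ be the limit in Proposition~\ref{characteristic} for $Q_i(n)=P_i(j!n+r_j)$. We claim that
\begin{equation}\label{component}
\liminf_{j\to\infty}L_j(\mu,1_A)\geq\sigma^{(R)}(\mu(A)/2)
\end{equation}
when $\mu$ is ergodic and $\mu(A)>0$.

Let $0<\ve\leq\mu(A)/2$. There is a continuous $[0,1]$-valued function $f$ on an $s$-step nilsystem factor that is within $\ve$ of $\E(1_A|\mathcal{Z}_s)$ in $L^1$. Then $\int f\,d\mu\geq\mu(A)/2$, and $|L_j(\mu,1_A)-L_j(\mu,f)|\leq(m+1)\ve$ for all $j$. Write $f(T^nx_0)=F(g(n)\Gamma)$ as above. Unique ergodicity gives $\int f\,d\mu=\E_{x\in\Z}F(g(x)\Gamma)$ and
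\[
L_j(\mu,f)=\E_{x,y\in\Z}\prod_{i=0}^mF\big(g(x+P_i(j!y+r_j))\Gamma\big),
\]
as one sees by averaging over boxes $[M_N]\times[N]$ with $M_N$ growing rapidly. Theorem~\ref{main}, applied with $g_\nu=g$ for all $\nu$, shows that $L_j(\mu,f)\geq\sigma^{(R)}(\mu(A)/2)$ for all large $j$. Letting $\ve\to0$ proves~\eqref{component}.

For general $\mu$, the ergodic components that give $A$ measure at least $\alpha/2$ have total weight at least $\alpha/2$. By dominated convergence, $L_j(\mu,1_A)$ is the average of the corresponding quantities over the components. Fatou's lemma and~\eqref{component} give $\liminf_jL_j(\mu,1_A)\geq\frac{\alpha}{2}\sigma^{(R)}(\alpha/4)$. Fix $j$ with $L_j(\mu,1_A)\geq\frac{\alpha}{4}\sigma^{(R)}(\alpha/4)$. The limit defining $L_j$ is uniform over long intervals, so the measure of the intersection in Theorem~\ref{ergodic} is at least
\[
\tfrac{\alpha}{8}\sigma^{(R)}(\alpha/4)\geq\sigma^{(R+2)}(\alpha)
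\]
for a syndetic set of $n$.
\end{proof}

\section{The distribution of polynomial progressions on a nilmanifold}\label{distribution}

In this section, we express the limit in Theorem~\ref{main} as an average of integrals over subnilmanifolds. Orbits of this kind have been studied by Leibman~\cite{L4} and Kuca~\cite{K2}~\cite{K3}. We will not need a full description of the subnilmanifolds, only a convenient set of generators for their Lie algebra.

\begin{proposition}\label{limit}
Let $G/\Gamma$ be a filtered nilmanifold of degree $s$, and let $(g_\nu)_{\nu\in\N}$ be polynomial sequences with $g_\nu(0)=1$. There exist $W_0\in\N$, elements $c_1,\dots,c_{W_0}\in\exp(\fg_\Q)$, and a finite set $\W\subset\fg_\Q[t]$ of polynomials of degree at most $s$ such that the following holds.

Let $\fh\subset\fg^{m+1}$ be the Lie algebra generated by
\[
\{w^P(x,y):w\in\W,\ x,y\in\R\}.
\]
Let $\Gamma_a:=c_a\Gamma c_a^{-1}$, and let $\mu_{\fh,a}$ be the measure associated with $\fh$ on $(G/\Gamma_a)^{m+1}$. If $W_0$ divides $W,P_1(r),\dots,P_m(r)$, then
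\[
\lim_\U\E_{x,y\in\Z}\prod_{i=0}^mF_i\big(g_\nu(x+P_i(Wy+r))\Gamma\big)=\E_{a\in[W_0]}\int\prod_{i=0}^mF_i(z_ic_a\Gamma)\,d\mu_{\fh,a}(z)
\]
for all continuous $F_0,\dots,F_m:G/\Gamma\to\C$.
\end{proposition}

The values of a vector-valued polynomial span the same space as its coefficients, so $\fh$ is rational. Note also that $z_ic_a\Gamma$ depends only on $z_i\Gamma_a$.

The input from equidistribution theory is the following consequence of a theorem of Green and Tao.

\begin{lemma}\label{gt}
Let $H/\Delta$ be a filtered nilmanifold with Lie algebra $\fh$, let $\Phi:H/\Delta\to\C$ be continuous, and let $\ve>0$. There is a finite set $\mathcal{E}$ of nonzero linear maps $\eta:\fh\to\R$, each vanishing on $[\fh,\fh]$ and rational on $\fh_\Q$, with the following property. If $u$ is a polynomial sequence in two variables and
\[
\Big|\E_{x,y\in\Z}\Phi(u(x,y)\Delta)-\int\Phi\,d\mu_\fh\Big|>\ve,
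\]
then $\eta(\log u(x,y))$ is constant modulo $1$ on $\Z^2$ for some $\eta\in\mathcal{E}$.
\end{lemma}
\begin{proof}
Approximate $\Phi$ by a Lipschitz function. The hypothesis then says that $(u(x,y)\Delta)_{(x,y)\in[N]^2}$ fails to be $\delta$-equidistributed for all large $N$, where $\delta>0$ does not depend on $u$ or $N$. Apply Theorem~8.6 of~\cite{GT}, in the case of equal side lengths. It gives a nontrivial horizontal character, from a finite set independent of $u$ and $N$, whose composition with $u$ has all of its nonconstant coefficients in the basis $\binom{x}{i}\binom{y}{j}$ within $O(1/N)$ of an integer. One character occurs for infinitely many $N$, and for that character the coefficients are integers. A horizontal character has the form $\eta\circ\log$ modulo $1$, with $\eta$ as in the statement.
\end{proof}

Next we remove the rational part of $g_\nu$. The lemma below is a variant of the factorization theorem of~\cite{GT}. It differs in that it normalizes the logarithmic derivative, and does so for all coefficients of all degrees at once. We call sequences of real numbers $(\theta_{w,\nu})_\nu$, indexed by $w$ in a finite set, \textit{independent} if the only rationals $q_w$ for which $\sum_wq_w\theta_{w,\nu}\in\Z$ for almost all $\nu$ are $q_w=0$.

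\begin{lemma}\label{factor}
Let $g_\nu$ be as in Proposition~\ref{limit}. We can write $g_\nu=h_\nu\gamma_\nu$, where $h_\nu$ and $\gamma_\nu$ are polynomial sequences with $h_\nu(0)=\gamma_\nu(0)=1$, in such a way that the following hold for almost all $\nu$.
\begin{enumerate}[(i)]
\item The coefficients of $\log\gamma_\nu$ lie in $Q^{-1}L$, for a fixed $Q\in\N$.
\item We have
\[
h_\nu'(t)h_\nu(t)^{-1}=\sum_{w\in\W}\theta_{w,\nu}w'(t),
\]
where $\W\subset\fg_\Q[t]$ is a fixed finite set of polynomials of degree at most $s$ with zero constant term, and the sequences $(\theta_{w,\nu})_\nu$ are independent.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbf{R}$ be the $\Q$-vector space of real sequences, two sequences being identified if they agree for almost all $\nu$. Let $\mathbf{Q}\subset\mathbf{R}$ be the $\Q$-span of the integer sequences. Choose a $\Q$-linear complement $V$ of $\mathbf{Q}$, and let $\pi:\mathbf{R}\to\mathbf{Q}$ be the projection with kernel $V$. We apply $\pi$ to sequences of $\fg$-valued polynomials of bounded degree by applying it to each coordinate of each coefficient, using the basis of $L$. Since $\pi$ is $\Q$-linear, it preserves the property of lying in a given rational subspace.

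For a polynomial sequence $h=\exp(X)$ with $h(0)=1$, write
\[
\omega(h):=h'h^{-1}=\sum_{n\geq0}\frac{(\ad X)^nX'}{(n+1)!}.
\]
This is a polynomial whose coefficient of $t^{j-1}$ lies in $\fg_j$, so it has degree less than $s$.

We show by induction on $e=1,\dots,s+1$ that there is a factorization satisfying~(i) for which $\pi(\omega(h_\nu))$ has coefficients in $\fg_e$. For $e=1$, take $\gamma_\nu=1$. Given such a factorization for some $e\leq s$, define $\rho_\nu$ by $\rho_\nu(0)=0$ and $(\rho_\nu')_\nu=\pi((\omega(h_\nu))_\nu)$. The coefficient of $t^j$ in $\rho_\nu$ lies in $\fg_j\cap\fg_e$, and the coordinates of these coefficients have a common denominator independent of $\nu$. Replace $h_\nu$ by $h_\nu\exp(-\rho_\nu)$ and $\gamma_\nu$ by $\exp(\rho_\nu)\gamma_\nu$. Property~(i) persists, with a larger $Q$, by the Baker--Campbell--Hausdorff formula. Also,
\[
\omega(h_\nu\exp(-\rho_\nu))=\omega(h_\nu)+\Ad(h_\nu)\,\omega(\exp(-\rho_\nu))\equiv\omega(h_\nu)-\rho_\nu'\pmod{\fg_{e+1}},
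\]
and $\pi$ annihilates $(\omega(h_\nu)-\rho_\nu')_\nu$. This completes the inductive step.

When $e=s+1$, every coordinate of every coefficient of $(\omega(h_\nu))_\nu$ lies in $V$. Expand these finitely many elements in a basis $\theta_1,\dots,\theta_n$ of their $\Q$-span. This gives $\omega(h_\nu)=\sum_l\theta_{l,\nu}w_l'$, with $w_l\in\fg_\Q[t]$ of degree at most $s$ and $w_l(0)=0$. The $w_l$ are distinct, since otherwise the span would have dimension less than $n$. The $\theta_l$ are independent because $V\cap\mathbf{Q}=\{0\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{limit}]
Apply Lemma~\ref{factor}, and consider only those $\nu$ for which its conclusions hold.

We deal with $\gamma_\nu$ first. The map $(X,Y)\mapsto\log(\exp(-X)\exp(X+Y))$ is a polynomial with rational coefficients that vanishes when $Y=0$. So there is $W_0\in\N$ for which it sends $Q^{-1}L\times W_0Q^{-1}L$ into $L$. Thus, for $X\in Q^{-1}L$, the coset $\exp(X)\Gamma$ depends only on $X$ modulo $W_0Q^{-1}L$. It follows that, for $n\in\Z$, the coset $\gamma_\nu(n)\Gamma$ depends only on $n$ modulo $W_0$ and lies in a finite set independent of $\nu$. We may therefore pick $c_1,\dots,c_{W_0}\in\exp(\fg_\Q)$ such that, for almost all $\nu$,
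\[
\gamma_\nu(n)\Gamma=c_a\Gamma\qquad\text{whenever }n\equiv a\pmod{W_0}.
\]
If $x\equiv a$ and $y\equiv r$ modulo $W_0$, then $x+P_i(y)\equiv a$, and so
\[
g_\nu(x+P_i(y))\Gamma=h_\nu(x+P_i(y))c_a\Gamma
\]
for every $i$.

Fix $a\in[W_0]$, and set $u_\nu(x,y):=h_\nu^P(W_0x+a,Wy+r)$. After splitting $x$ into residue classes, it suffices to show that
\begin{equation}\label{equi}
\lim_\U\E_{x,y\in\Z}\Phi(u_\nu(x,y)\Gamma_a^{m+1})=\int\Phi\,d\mu_{\fh,a}
\end{equation}
for every continuous function $\Phi$ on $(G/\Gamma_a)^{m+1}$.

By part~(ii) of Lemma~\ref{factor} and the chain rule,
\begin{equation}\label{mc}
(dh_\nu^P)(h_\nu^P)^{-1}=d\Big(\sum_{w\in\W}\theta_{w,\nu}w^P\Big).
\end{equation}
Both sides are polynomial in $(x,y)$, so~\eqref{mc} also holds on $\C^2$, with values in the complexification of $\fg^{m+1}$. At the point $(0,y_0)$ we have $h_\nu^P=1$ and $w^P=0$. The right side of~\eqref{mc} takes values in $\fh\otimes\C$, so $h_\nu^P$ takes values in $\exp(\fh\otimes\C)$. At real points its logarithm is real, and so it takes values in $H:=\exp(\fh)$.

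If $\eta:\fh\to\R$ is linear and vanishes on $[\fh,\fh]$, then $\eta\circ\log$ extends to a homomorphism $\exp(\fh\otimes\C)\to\C$. Applying $\eta$ to~\eqref{mc} and integrating from $(0,y_0)$ gives
\begin{equation}\label{eta}
\eta(\log h_\nu^P(x,y))=\sum_{w\in\W}\theta_{w,\nu}\,\eta(w^P(x,y)).
\end{equation}

The polynomial $\log u_\nu$ has total degree at most $sd$. Hence $u_\nu$ is a polynomial sequence in $H$ for the filtration whose $j$th term, for $j\geq1$, is $C^{\lceil j/(sd)\rceil}\fh$. Suppose that~\eqref{equi} fails. Apply Lemma~\ref{gt} with $\Delta=H\cap\Gamma_a^{m+1}$. Since $\mathcal{E}$ is finite, there is a single $\eta\in\mathcal{E}$ for which $\eta(\log u_\nu)$ is constant modulo $1$ on $\Z^2$ for almost all $\nu$. By~\eqref{eta}, for all $x,y\in\Z$ and almost all $\nu$,
\[
\sum_{w\in\W}\theta_{w,\nu}\big(\eta(w^P(W_0x+a,Wy+r))-\eta(w^P(a,r))\big)\in\Z.
\]
The coefficients of the $\theta_{w,\nu}$ are rational, so they vanish by independence. Each polynomial $\eta\circ w^P$ is therefore constant, and evaluating at $(0,y_0)$ shows that it is zero. Thus $\eta$ vanishes on $[\fh,\fh]$ and on a generating set of $\fh$, so $\eta=0$. This contradiction proves~\eqref{equi}.
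\end{proof}

\section{The inductive step and the proof of Theorem~\ref{main}}\label{pf}

By Proposition~\ref{limit}, it remains to bound $\mu_\fh(B^{m+1})$ from below in terms of the measure of $B$. We do this by joining the diagonal to $\fh$ by a short chain of subalgebras.

\subsection{A model case}
Consider the progression $x,x+y,x+2y,x+y^2$ and a set of the form
\[
A=\{x\in\F_p:(x/p,x^2/p)\in B\},
\]
where $B\subset\T^2$ is Jordan measurable with measure $\alpha$. The polynomials $x$, $x^2$, $y$, $2xy$, $y^2$, and $(x+y^2)^2$ are linearly independent. So, as $p\to\infty$, the density of progressions in $A$ tends to the measure of $B^4$ inside the six-dimensional torus
\begin{equation}\label{torus}
\big\{\big((u,v),\ (u+a,v+b+c),\ (u+2a,v+2b+4c),\ (u+c,e)\big)\big\}\subset(\T^2)^4.
\end{equation}
The parameter $c$ appears in a first coordinate and also in two second coordinates. This is the effect of~\eqref{identity}.

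Lemma~\ref{step} below says, in this setting, that if $X$ is tangent to a subtorus and $J\in\{0,1,2\}^4$, then we may enlarge the subtorus in the direction $JX$ at the cost of applying $\sigma_3$ to the measure of $B^4$. We use the two multipliers
\[
J^{(0)}=(0,1,2,0)\qquad\text{and}\qquad J^{(1)}=(0,1,2,2),
\]
which are the values of $\frac{d}{dy}(0,y,2y,y^2)$ at $y=0$ and $y=1$.

Start from the diagonal $a=b=c=0$, $e=v$, on which $B^4$ has measure $\alpha$. Taking $X=((0,1),(0,1),(0,1),(0,1))$ with $J^{(0)}$ and then with $J^{(1)}$ frees the parameters $b$ and $e$. Taking $X=((1,0),(1,0),(1,0),(1,0))$ with $J^{(0)}$ frees $a$. The vector
\[
X=((1,0),(1,2),(1,4),(1,0))
\]
is now tangent to the subtorus that we have built, as it corresponds to $u=1$ and $b=2$. Multiplying it by $J^{(1)}$ gives
\[
J^{(1)}X=((0,0),(1,2),(2,8),(2,0)),
\]
which is the tangent vector to~\eqref{torus} with $a=1$ and $c=2$. This frees $c$, and we conclude that $B^4$ has measure at least $\sigma_3^{(4)}(\alpha)$ in~\eqref{torus}.

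The flow used in the last step moves the four points at different velocities. It becomes available only after the earlier steps have been carried out.

\subsection{Proof of Theorem~\ref{main}}
In a nonabelian group, adjoining new directions also adjoins their commutators. The next lemma shows that this costs only a bounded number of further applications of $\sigma_k$. We prove it in Section~\ref{lemmas}.

\begin{lemma}\label{ind}
Let $G/\Gamma$ be a nilmanifold with $C^{s+1}\fg=\{0\}$, and let $B\subset G/\Gamma$ be a Borel set. Let $\fn\subset\fg^{m+1}$ be a rational subalgebra, let $\fa\subset\fn$ be a rational subspace, and let $J\in\Z^{m+1}$ satisfy $\max_iJ_i-\min_iJ_i<k$. If $\fq$ is the Lie algebra generated by $\fn$ and $J\fa$, then
\[
\mu_\fq(B^{m+1})\geq\sigma_k^{(s^2)}\big(\mu_\fn(B^{m+1})\big).
\]
\end{lemma}

For integers $0\leq r<sd$, set $J^{(r)}:=(P_0'(r),\dots,P_m'(r))$. Let $k\geq3$ be an integer exceeding $|P_i'(r)-P_j'(r)|$ for all $i$ and $j$ and all such $r$. The following is the dimension-free bound described in the introduction.

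\begin{proposition}\label{positive}
Let $G/\Gamma$ be a nilmanifold with $C^{s+1}\fg=\{0\}$, and let $\W\subset\fg_\Q[t]$ be a finite set of polynomials of degree at most $s$. Let $\fg'\subset\fg$ be the Lie algebra generated by the values of the polynomials $w\in\W$, and let $\fh\subset\fg^{m+1}$ be the Lie algebra generated by the values of the $w^P$. Then
\[
\mu_\fh(B^{m+1})\geq\sigma_k^{(ds^4)}\big(\mu_{\fg'}(B)\big)
\]
for every Borel set $B\subset G/\Gamma$.
\end{proposition}
\begin{proof}
Let $\fd:=\{(X,\dots,X):X\in\fg'\}$, so that $\mu_\fd(B^{m+1})=\mu_{\fg'}(B)$. For $0\leq j\leq s$, let $\fv_j$ be the span of
\[
\{(w^{(j)})^P(x,y):w\in\W,\ x,y\in\R\},
\]
where $w^{(j)}$ is the $j$th derivative of $w$, and let $\fh_j$ be the Lie algebra generated by $\fd$ and $\fv_j$. All of these spaces are rational.

Each $w^{(j)}$ takes values in $\fg'$, and $w^{(s)}$ is constant, so $\fh_s=\fd$. For real $x$, the vector $w^P(x,y_0)=(w(x),\dots,w(x))$ is real and lies in $\fv_0\otimes\C$, so it lies in $\fv_0$. Hence $\fd\subset\fh$ and $\fh_0=\fh$.

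Fix $0\leq j<s$. For $0\leq r<sd$, let $\fa_r$ be the span of
\[
\{(w^{(j+1)})^P(x,r):w\in\W,\ x\in\R\},
\]
which is a rational subspace of $\fh_{j+1}$. We claim that
\begin{equation}\label{generate}
\fh_j\text{ is generated by }\fh_{j+1}\text{ and the spaces }J^{(r)}\fa_r,\quad 0\leq r<sd.
\end{equation}

Let $v=w^{(j)}$ with $w\in\W$. The chain rule gives
\[
\partial_xv^P(x,y)=(v')^P(x,y)\qquad\text{and}\qquad\partial_yv^P(x,r)=J^{(r)}(v')^P(x,r).
\]
The partial derivatives of $v^P$ take values in $\fv_j$, so $\fh_j$ contains $\fh_{j+1}$ and every $J^{(r)}\fa_r$.

Conversely, fix $x\in\R$. The polynomial $\partial_yv^P(x,y)$ has degree less than $sd$ in $y$. By Lagrange interpolation at $0,1,\dots,sd-1$, its coefficients lie in $\sum_rJ^{(r)}\fa_r$. Also $v^P(x,y_0)=(v(x),\dots,v(x))\in\fd$. Thus, for real $y$,
\[
v^P(x,y)=v^P(x,y_0)+\int_{y_0}^y\partial_yv^P(x,z)\,dz
\]
lies in the complexification of $\fd+\sum_rJ^{(r)}\fa_r$. It is a real vector, so it lies in that space. This proves~\eqref{generate}.

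Starting from $\fh_{j+1}$, adjoin the spaces $J^{(r)}\fa_r$ one at a time. At each stage $\fa_r$ is contained in the current subalgebra, so Lemma~\ref{ind} applies. After $sd$ stages we obtain
\[
\mu_{\fh_j}(B^{m+1})\geq\sigma_k^{(ds^3)}\big(\mu_{\fh_{j+1}}(B^{m+1})\big).
\]
Combining these inequalities for $j=s-1,\dots,0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first reduce to the case $g_\nu(0)=1$. Choose $\lambda_\nu\in\Gamma$ so that $b_\nu:=g_\nu(0)\lambda_\nu$ stays in a compact subset of $G$, and set $b:=\lim_\U b_\nu$. The polynomial sequence $\tilde g_\nu:=b_\nu^{-1}g_\nu\lambda_\nu$ satisfies $\tilde g_\nu(0)=1$ and $g_\nu(n)\Gamma=b_\nu\tilde g_\nu(n)\Gamma$. The functions $F(b_\nu\,\cdot)$ converge uniformly to $F(b\,\cdot)$ along $\U$. So we may replace $g_\nu$ by $\tilde g_\nu$ and $F$ by $F(b\,\cdot)$ without changing either limit in the theorem.

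Now apply Proposition~\ref{limit}. Define $F_a:G/\Gamma_a\to[0,1]$ by $F_a(z\Gamma_a):=F(zc_a\Gamma)$. Let $\fg'$ be as in Proposition~\ref{positive}, and let $\mu_{\fg',a}$ be the associated measure on $G/\Gamma_a$. The projection of $\fh$ to the zeroth coordinate is $\fg'$, so the zeroth marginal of $\mu_{\fh,a}$ is $\mu_{\fg',a}$. Proposition~\ref{limit}, applied to the functions $F,1,\dots,1$, therefore gives
\[
\E_{a\in[W_0]}\int F_a\,d\mu_{\fg',a}\geq\alpha.
\]

Set $B_a:=\{F_a\geq\alpha/2\}$. Then $\E_a\,\mu_{\fg',a}(B_a)\geq\alpha/2$, so $\mu_{\fg',a}(B_a)\geq\alpha/4$ for a proportion at least $\alpha/4$ of the $a\in[W_0]$. Apply Proposition~\ref{limit} to the functions $F,\dots,F$, and then Proposition~\ref{positive} on each $G/\Gamma_a$. The limit that we wish to bound is at least
\[
\Big(\frac\alpha2\Big)^{m+1}\E_{a\in[W_0]}\,\mu_{\fh,a}(B_a^{m+1})\geq\Big(\frac\alpha2\Big)^{m+1}\frac\alpha4\,\sigma_k^{(ds^4)}(\alpha/4).
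\]
By~\eqref{absorb}, this is at least $\sigma_k^{(R)}(\alpha)$ with $R:=ds^4+m+3$.
\end{proof}

\section{Proof of Lemma~\ref{ind}}\label{lemmas}

We begin with the case in which the larger algebra is abelian modulo the smaller one. A single application of $\sigma_k$ is then enough, however many dimensions are added.

\begin{lemma}\label{step}
Let $G/\Gamma$ be a nilmanifold, let $B\subset G/\Gamma$ be a Borel set, and let $J\in\Z^{m+1}$ satisfy $\max_iJ_i-\min_iJ_i<k$. Let $\fn\subset\fn^+$ be rational subalgebras of $\fg^{m+1}$ such that $[\fn^+,\fn^+]\subset\fn$ and $\fn^+=\fn+J\fb$ for some subspace $\fb\subset\fn$. Then
\[
\mu_{\fn^+}(B^{m+1})\geq\sigma_k\big(\mu_\fn(B^{m+1})\big).
\]
\end{lemma}
\begin{proof}
Write $E:=B^{m+1}$ and $\alpha:=\mu_\fn(E)$. We may assume that $\alpha>0$. Let $H:=\exp(\fn)$, $H^+:=\exp(\fn^+)$, and $\Delta:=H^+\cap\Gamma^{m+1}$. Since $\fn$ is rational and contains $[\fn^+,\fn^+]$, the set $H\Delta$ is a closed normal subgroup of $H^+$, and $Z:=H^+/H\Delta$ is a compact connected abelian Lie group. We write $Z$ additively and give it its Haar probability measure.

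Let $h\in H^+$. Since $H$ is normal in $H^+$, the translate $h_*\mu_\fn$ is the unique $H$-invariant probability measure on the $H$-orbit of the point $h\Gamma^{m+1}$. This orbit depends only on the image $z$ of $h$ in $Z$, so we may denote the measure by $\mu^z$. The average $\int_Z\mu^z\,dz$ is $H^+$-invariant and so equals $\mu_{\fn^+}$. Setting $D(z):=\mu^z(E)$, we obtain
\begin{equation}\label{fibers}
\mu_{\fn^+}(E)=\int_ZD(z)\,dz.
\end{equation}

Fix $z\in Z$. Because $\fn^+=\fn+J\fb$, there is $X\in\fb$ such that $z$ is the image of $\exp(JX)$. Then $tz$ is the image of $\exp(tJX)$ for every $t\in\Z$. Let $T$ be translation by $\exp(X)$ on $(G/\Gamma)^{m+1}$. It preserves $\mu_\fn$, since $X\in\fn$.

Let $j_0:=\min_iJ_i$. Suppose that a point $\xi=(\xi_0,\dots,\xi_m)$ satisfies $T^{jt}\xi\in E$ for all $j_0\leq j<j_0+k$. For each $i$, the $i$th coordinate of $\exp(tJX)\xi$ is $\exp(tJ_iX_i)\xi_i$. This is also the $i$th coordinate of $T^{J_it}\xi$, so it lies in $B$. Hence $\exp(tJX)\xi\in E$. It follows that
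\[
D(tz)\geq\mu_\fn\Big(\bigcap_{j=j_0}^{j_0+k-1}T^{-jt}E\Big)=\mu_\fn\Big(\bigcap_{j=0}^{k-1}T^{-jt}E\Big).
\]
With $N:=N_k(\alpha/2)$, Lemma~\ref{varnavides} now gives
\[
\frac1N\sum_{t=1}^ND(tz)\geq\sigma_k(\alpha)\qquad\text{for every }z\in Z.
\]

Since $Z$ is a torus, multiplication by any positive integer $t$ is surjective on $Z$ and so preserves Haar measure. Integrating the last inequality over $z$ and using~\eqref{fibers} proves the lemma.
\end{proof}

To deduce Lemma~\ref{ind}, we add the commutators starting from the deepest ones. By~\eqref{bracket}, each new commutator is $J$ times one that has already been added.

\begin{proof}[Proof of Lemma~\ref{ind}]
For $1\leq a\leq\ell\leq s$, let $Y_{\ell,a}$ be the span of the brackets
\[
[X_1,[X_2,\dots,[X_{\ell-1},X_\ell]\dots]]
\]
in which all of the entries lie in $\fn$ and at least $a$ of them lie in $\fa$. A bracket of length one is just its entry. The spaces $Y_{\ell,a}$ are rational, are contained in $\fn$, and decrease as $a$ increases. Write $J^a$ for $a$-fold multiplication by $J$. By~\eqref{bracket}, the space $J^aY_{\ell,a}$ is spanned by the brackets of length $\ell$ with $a$ entries from $J\fa$ and the remaining entries from $\fn$.

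For $1\leq\ell\leq s$ and $0\leq a\leq\ell$, define the rational subspace
\[
\fn_{\ell,a}:=\fn+C^{\ell+1}\fq+\sum_{b=1}^aJ^bY_{\ell,b}.
\]
Since $\fq$ is generated by $\fn$ and $J\fa$, the quotient $C^\ell\fq/C^{\ell+1}\fq$ is spanned by the brackets of length $\ell$ with entries in $\fn\cup J\fa$. Therefore $\fn_{\ell,\ell}=\fn+C^\ell\fq$, and we have a chain
\[
\fn=\fn_{s,0}\subset\fn_{s,1}\subset\dots\subset\fn_{s,s}=\fn_{s-1,0}\subset\dots\subset\fn_{1,0}\subset\fn_{1,1}=\fq
\]
with $s(s+1)/2\leq s^2$ inclusions.

We check that Lemma~\ref{step} applies to each inclusion $\fn_{\ell,a-1}\subset\fn_{\ell,a}$. First,
\[
[\fn_{\ell,\ell},\fn_{\ell,\ell}]\subset\fn+C^{\ell+1}\fq=\fn_{\ell,0}.
\]
So every space in the chain is a subalgebra, and $[\fn_{\ell,a},\fn_{\ell,a}]\subset\fn_{\ell,a-1}$. Second,
\[
\fn_{\ell,a}=\fn_{\ell,a-1}+J\fb,\qquad\text{where }\fb:=J^{a-1}Y_{\ell,a}.
\]
If $a=1$, then $\fb\subset\fn$. If $a\geq2$, then $\fb\subset J^{a-1}Y_{\ell,a-1}$. In both cases $\fb\subset\fn_{\ell,a-1}$, as required.

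Applying Lemma~\ref{step} along the chain, and using that $\sigma_k$ is nondecreasing with $\sigma_k(\alpha)\leq\alpha$, we conclude that $\mu_\fq(B^{m+1})\geq\sigma_k^{(s^2)}(\mu_\fn(B^{m+1}))$.
\end{proof}

\end{document}
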